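\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Core}{\mathcal K}
\begin{document}

\title{On the exact activation barrier of Kac $p$-spin glasses near the Kauzmann temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the equilibrium relaxation time $\tau$ of the spherical Kac $p$-spin glass near the Kauzmann temperature, including the constant in the exponent. For even $p\ge4$ and dimension $d\ge2$, I prove that
$\log\tau=(1+o(1))\,\omega_d(d-1)^{d-1}\Upsilon^dR^d/\Sigma^{d-1}$.
Here $R$ is the interaction range, $\Sigma$ the configurational entropy, $\omega_d$ the volume of the unit ball and $\Upsilon$ the replica symmetric surface tension. The range tends to infinity first, in a system whose size is a large multiple of $R$, and then $T\downarrow T_K$. The lower bound comes from a free-energy bottleneck. The matching upper bound comes from growing a droplet, shell by shell, at a slightly higher temperature. No replica ansatz is assumed.
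\end{abstract}

\section{Introduction}

Between its dynamical temperature $T_d$ and its Kauzmann temperature $T_K$, the mean-field $p$-spin model is described by exponentially many metastable states. Their logarithmic number per spin is the configurational entropy $\Sigma$, which vanishes at $T_K$. With interactions of finite range these states should decay. In the random first order picture they do so through droplets, which gain $\Sigma$ per unit volume and pay a surface cost \cite{KTW,BB}.

Kac models allow this picture to be tested on a microscopic Hamiltonian. Their thermodynamics converges to mean-field theory as the range $R$ grows \cite{FT}. Franz \cite{F06}, building on \cite{F05,Fepl}, argued that their relaxation time is set by a barrier $R^dC(T)/\Sigma^{d-1}$, obtained from a replica symmetric instanton. That argument leaves two questions open.

The first is whether the instanton is the right one. Solutions that break replica symmetry exist \cite{DSW,FM}, and it was suggested in \cite{F06} that others might even change the exponent $d-1$. The second is whether the dynamics attains the barrier. A static barrier only bounds the relaxation time from below, because the configurations on top of it may be hard to reach.

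Later replica computations gave the mosaic length \cite{FM} and a surface tension \cite{ZF}. On the rigorous side, Montanari and Semerjian \cite{MS} bound the relaxation time of discrete spin systems by the exponential of the point-to-set \emph{volume}. In mean field, metastability and shattering give exponential lower bounds \cite{BJ,AMS}. A sharp nucleation constant is known for the kinetic Ising model \cite{SS}, where monotonicity is available. I know of no such result for a finite-range spin glass.

In this paper I answer both questions to leading order near $T_K$, with the limits taken in the order stated in the abstract. The relaxation time of the Langevin dynamics is given by the thin-wall action of the replica symmetric droplet, with its exact constant.

The main new step is the upper bound. The critical droplet has radius of order $\lambda=1/\Sigma$ in units of $R$, and action of order $\lambda^{d-1}$. Lower the inverse temperature inside it by $\delta$, with $\lambda^{-1}\ll\delta\ll\lambda^{-1/2}$. The cost of doing so is of order $\delta^2\lambda^d$, which is negligible. The heated material, however, forgets its boundary over a length $1/\delta\ll\lambda$. The droplet can therefore be grown by resampling thin shells, and each shell is cheap to equilibrate.

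Several tools are borrowed. They are planting (see \cite{KZ}), Guerra's interpolation \cite{G} applied at fixed overlap as in \cite{FT,EK}, the Bayesian interpolation of \cite{LMLKZ}, and canonical paths \cite{Mar}. The thin-wall estimates are in the spirit of \cite{AB}.

\section{The spherical Kac model}

Take a periodic lattice of side $L$ in dimension $d\ge2$, divided into boxes of side $\ell$. Box $x$ carries $\sigma_x\in\mathbb R^n$ with $|\sigma_x|^2=n=\ell^d$, and $d\sigma$ is the product of the uniform probability measures. Lengths are measured in units of $R$, so that the torus has side $M=L/R$. Functions of $x$ are regarded as step functions, and $n\sum_x=N\int$ with $N=R^d$. The overlap profile of two configurations is $q_x(\sigma,\eta)=\sigma_x\cdot\eta_x/n$.

Let $\psi\ge0$ be bounded, radial, non-increasing and supported in the unit ball, with $\int\psi=1$. For a step function $q$, let $\hat q=wq$ be the box average of $\psi*q$. The matrix $w$ is symmetric and stochastic. As $\ell/R\to0$, we have $\hat q-\psi*q\to0$ uniformly over $|q|\le1$.

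Fix an even $p\ge4$. With $J=(J_x)$ a standard Gaussian vector, minus the energy is
\[
H(\sigma)=\sum_xJ_x\cdot\Phi_x(\sigma),\qquad
\Phi_x(\sigma)=\sqrt n\,\Big[\big(\sqrt{w_{xy}/n}\,\sigma_y\big)_y\Big]^{\otimes p},
\]
so that $\E H(\sigma)H(\eta)=\Phi(\sigma)\cdot\Phi(\eta)=N\int\hat q^{\,p}$. This is the model of \cite{F06}, with the spherical constraints imposed exactly and the kernel averaged over boxes.

The Gibbs measure is $\mu=Z^{-1}e^{\beta H}d\sigma$. The Langevin dynamics has generator $\mathcal L=\Delta+\beta\nabla H\cdot\nabla$ on the product of spheres, and is started from $\mu$. Averaging over both disorder and trajectories, put
\[
C(t)=\E\,q_x(\sigma(0),\sigma(t)),\qquad \tau_c=\inf\{t:C(t)\le c\}.
\]
The Kac limit will always mean $R\to\infty$ with $\log R\ll\ell\ll R$.

\subsection{The relaxation time}

The replica symmetric Franz--Parisi potential \cite{FP} is
\[
V_\beta(q)=-\tfrac{\beta^2}2q^p-h(q),\qquad h(q)=\tfrac12[q+\log(1-q)],\qquad 0\le q<1 .
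\]
Let $\beta_K$ be the largest $\beta$ for which $V_\beta\ge0$. We have
\[
2V_\beta'(q)=\frac q{1-q}\big[1-\beta^2pq^{p-2}(1-q)\big].
\]
Hence for $\beta$ near $\beta_K$ there are exactly two local minima, $0$ and $q_\beta$, both non-degenerate. Write $V_K$ and $q_K$ for the quantities at $\beta_K$. The configurational entropy is
\[
\Sigma=V_\beta(q_\beta)\sim\beta_Kq_K^p(\beta_K-\beta),
\]
and I put $\lambda=1/\Sigma$. Since $V_\beta=V_K+\frac12(\beta_K^2-\beta^2)q^p$, for $\beta$ slightly below $\beta_K$,
\begin{equation}\label{Vlow}
V_\beta(q)\ge c\,(\beta_K-\beta)\,q^2 .
\end{equation}

Spatial variations cost $k_q=\psi*(q^p)-(\psi*q)^p\ge0$. The surface tension is
\begin{equation}\label{ups}
\Upsilon=\inf_\varphi\int_{\mathbb R}\Big[V_K(\varphi)+\tfrac{\beta_K^2}2k_\varphi\Big]dz .
\end{equation}
The infimum is over non-decreasing $\varphi$ equal to $0$ far to the left and to $q_K$ far to the right, and $k_\varphi$ is computed with the one-dimensional marginal of $\psi$. A step profile shows that $\Upsilon<\infty$. Positivity is proved in Section 4.1.

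Let $P(v)=d\omega_d^{1/d}v^{(d-1)/d}$ be the perimeter of a ball of volume $v$, and put
\begin{equation}\label{B}
\B=\max_v\,[\Upsilon P(v)-\Sigma v]=\frac{\omega_d(d-1)^{d-1}\Upsilon^d}{\Sigma^{d-1}} .
\end{equation}
The maximum is attained at $v_c=\omega_d((d-1)\Upsilon\lambda)^d$.

\begin{thm}
For every $\varepsilon\in(0,1)$ there are $K<\infty$ and $\beta_0<\beta_K$ such that, for each $\beta\in(\beta_0,\beta_K)$, the following holds in the Kac limit with $L/R\ge K\lambda$.

(i) If $L/R$ stays bounded and $t\le e^{(1-\varepsilon)\B R^d}$, then $\liminf C(t)\ge q_\beta$.

(ii) If $t\ge e^{(1+\varepsilon)\B R^d}$, then $\limsup\E\,q_x(\sigma(0),\sigma(t))^2\le\varepsilon^2$, and hence $\limsup C(t)\le\varepsilon$.
\end{thm}

Consequently, for every threshold $c\in(0,q_K)$,
\begin{equation}\label{main}
\lim_{\beta\uparrow\beta_K}\ \lim_{L/R\to\infty}\ \lim_{R\to\infty}\ \frac{\Sigma^{d-1}\log\tau_c}{R^d}=\omega_d(d-1)^{d-1}\Upsilon^d,
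\end{equation}
where the inner limits may be read as either upper or lower limits. In three dimensions $\B=16\pi\Upsilon^3/(3\Sigma^2)$.

In the proofs, $c$ and $C$ denote positive constants. An event is \emph{overwhelming} if its probability is at least $1-e^{-cN}$ for large $R$, where $c$ may depend on all parameters that stay fixed in the Kac limit.

\subsection{The planted ensemble}

Two facts from mean-field theory will be used. The first is Gaussian interpolation. If $X,X'$ are independent centred Gaussian fields whose covariances differ by $\Delta(\rho,\rho')$, then
\begin{equation}\label{interp}
\frac d{ds}\E\log\int e^{\sqrt sX+\sqrt{1-s}X'}d\rho=\frac12\E\big\langle\Delta(\rho,\rho)-\Delta(\rho,\rho')\big\rangle .
\end{equation}

The second is a case of the Crisanti--Sommers formula \cite{T,Ch}; see also Theorem 1.1 and the extremality criterion in \cite{HS}. Consider a spherical model with covariance $n\xi(t)$, where $\xi$ is a polynomial with non-negative coefficients and $\xi(0)=0$. For $t_*\in[0,1)$ put
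\[
\Psi(t)=\xi'(t)-\int_0^t(1-\max(u,t_*))^{-2}du .
\]
If $\int_0^t\Psi$ is maximal at $t=t_*$, then the free energy per spin converges to
\begin{equation}\label{CS}
\tfrac12\Big[\xi(1)-\xi(t_*)+\frac{t_*}{1-t_*}+\log(1-t_*)\Big].
\end{equation}

In the planted law $\PP_\theta$, the configuration $\sigma$ is uniform and $J=G+\theta\Phi(\sigma)$, with $G$ an independent standard Gaussian vector. Given $J$, the law of $\sigma$ is then the Gibbs measure at inverse temperature $\theta$.

\begin{lem}\label{transfer}
Let $\beta<\beta_K$. Consider an event that depends only on $(\sigma_x,J_x)$ in a region of bounded size, and possibly on independent auxiliary randomness. If it is overwhelming under $\PP_\beta$, then its probability tends to one in equilibrium, uniformly in $L$.
\end{lem}

\begin{proof}
By Jensen's inequality $\int\hat q^{\,p}\le\int q^p$, with equality when $q\equiv1$. By (\ref{interp}), $\E\log Z$ is therefore at least the free energy of independent mean-field boxes. For $\xi=\beta^2t^p$ and $t_*=0$ we have $\Psi=-2V_\beta'$, so (\ref{CS}) applies and gives $\E\log Z\ge(\beta^2/2-o(1))L^d$.

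The relative entropy of the equilibrium law of $(J,\sigma)$ with respect to $\PP_\beta$ is $\beta^2L^d/2-\E\log Z$, which is thus $o(L^d)$. In the variables $(\sigma_x,G_x)$, the law $\PP_\beta$ is a product over boxes, and both laws are translation invariant. By superadditivity of relative entropy over disjoint translates, the marginal on a bounded region has relative entropy $o(N)$. An event of planted probability at most $e^{-cN}$ then has equilibrium probability at most $(o(N)+\log2)/(cN)$.
\end{proof}

\subsection{Constrained free energies}

Let $D$ be a fixed ball or annulus, or the whole torus with $M$ bounded. A box belongs to $D$ if its centre does. For a set $\mathcal Q$ of profiles define
\[
Z_D(\sigma;\mathcal Q)=\int1_{q(\sigma,\eta)\in\mathcal Q}\;e^{\theta[H(\eta)-H(\sigma)]}\,d\eta_D,\qquad\eta=\sigma\text{ off }D,
\]
and write $Z_D(\sigma)$ when there is no constraint. For profiles with $|q|<1$ on $D$ and $q=1$ off $D$, the action of \cite{F06} reads
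\[
S_{\theta,D}[q]=\int_DV_\theta(|q|)+\frac{\theta^2}2\int k_q .
\]
Put $s_\theta(D)=\inf S_{\theta,D}$ and $F_\theta(D)=-\theta^2|D|/2-s_\theta(D)$, both zero for $D=\emptyset$. Since $k_{|q|}\le k_q$, the infimum may be taken over $q\ge0$. Note that
\begin{equation}\label{form}
-\frac{\theta^2}2|D|-S_{\theta,D}[q]=\int_Dh(|q|)-\frac{\theta^2}2\int\big(1-(\psi*q)^p\big).
\end{equation}
As $h\le0$ and $h(0)=0$, this form shows that replacing $D$ by its union of boxes, and $\psi*q$ by $\hat q$, changes the variational problem by $o(1)$.

\begin{prop}\label{statics}
For every $\zeta>0$ the following events are overwhelming under $\PP_\theta$.

(a) $\log Z_D(\sigma;\mathcal Q)\le N(-\theta^2|D|/2-s+\zeta)$, if $s$ is bounded and $S_{\theta,D}\ge s$ on $\mathcal Q$.

(b) $|\log Z_D(\sigma)-NF_\theta(D)|\le N\zeta$.

(c) On the torus, for $\theta=\beta$ near $\beta_K$,
\[
\log Z_D(\sigma;\|q-q_\beta\|_\infty\le\zeta)\ge-N[(\beta^2/2+\Sigma)M^d+\zeta].
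\]
\end{prop}

\begin{proof}
Fix $\sigma$. Under $\PP_\theta$,
\[
\theta[H(\eta)-H(\sigma)]=\theta G\cdot(\Phi(\eta)-\Phi(\sigma))-\theta^2N\int(1-\hat q^{\,p}).
\]
Write $\eta_x=q_x\sigma_x+\sqrt{1-q_x^2}\,\rho_x$, where $\rho_x\perp\sigma_x$ is uniform on the sphere of radius $\sqrt n$. The variable $q_x$ has density $c_n(1-q_x^2)^{(n-3)/2}$, with $c\le c_n\le C\sqrt n$. Put
\[
Y(q)=\log\int e^{\theta G\cdot(\Phi(\eta)-\Phi(\sigma))}d\rho .
\]
Both $Y(q)$ and $\log Z_D$ are $C\sqrt N$-Lipschitz in $G$. On the overwhelming event that the relevant part of $G$ has norm at most $R^C$, the function $Y$ is also $R^{C'}$-Lipschitz in the angles $\arccos q_x$. A grid of angles with mesh $R^{-C''}$ has $e^{o(N)}$ points, because $n\gg\log R$. Gaussian concentration and a union bound thus make $\sup_q|Y(q)-\E Y(q)|\le\zeta N$ overwhelming.

\emph{Upper bound.} Let $r$, with $r=1$ off $D$ and $r_x\in[q_x^2,1)$ on $D$, minimize
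\[
\mathcal C(r)=\frac{\theta^2}2\int(1-\hat r^{\,p})+\frac12\int_D\Big[\log(1-r)+\frac{r-q^2}{1-r}\Big].
\]
A minimizer exists, since $\mathcal C\to\infty$ when some $r_x\to1$. Put $b_x^2=\theta^2p\,(w\hat r^{\,p-1})_x$. The derivative in $r_x$ is a positive multiple of $(r_x-q_x^2)/(1-r_x)^2-b_x^2$. It is non-positive at the endpoint $r_x=q_x^2$, so it vanishes at the minimizer in all cases.

Apply (\ref{interp}) with $X=\theta G\cdot\Phi(\eta)$ and $X'=\sum_xb_xz_x\cdot\eta_x$, where $z$ is standard Gaussian. For two replicas with overlap profile $Q$, convexity gives
\[
\Delta=\theta^2N\int(\hat Q^p-p\hat r^{\,p-1}\hat Q)\ge\theta^2N(1-p)\int\hat r^{\,p}.
\]
Hence
\[
\E Y(q)\le\E\log\int e^{X'}d\rho+\frac{\theta^2N}2\int(1-\hat r^{\,p})-\frac n2\sum_xb_x^2(1-r_x).
\]
The first term splits over boxes. By Laplace's method, and uniformly in $q$, its contribution from box $x$ plus $\frac n2\log(1-q_x^2)$ is at most
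\[
n\max_{q_x^2\le y<1}\Big[b_x\sqrt{y-q_x^2}+\tfrac12\log(1-y)\Big]+o(n).
\]
The bracket is concave in $y$ and stationary at $y=r_x$. Therefore
\[
\E Y(q)+\frac n2\sum_{x\in D}\log(1-q_x^2)\le N\mathcal C(r)+o(N)\le N\mathcal C(|q|)+o(N).
\]
Now add $-\theta^2N\int(1-\hat q^{\,p})$ and use $|\hat q|\le w|q|$. The result is at most $N$ times (\ref{form}), up to $o(N)$. The remaining factor $\prod_x(1-q_x^2)^{-3/2}$ is at most $\exp(3N(S_{\theta,D}[q]+C)/n)$. Integrating over $q$ proves (a) and the upper bound in (b).

\emph{Lower bound.} The quantity $-\E\log Z_D$ is the mutual information between $\sigma_D$ and $J$, given $\sigma$ off $D$. Take a step profile $m$ with $0\le m<1$ on $D$ and $m=1$ off $D$, and now put $b_x^2=\theta^2p\,(w\hat m^{p-1})_x$. Let $I(s)$ be the same information for the observations
\[
\sqrt s\,\theta\Phi(\sigma)+G,\qquad \sqrt{1-s}\,b_x\sigma_x+z_x .
\]
Let $q$ be the overlap of $\sigma$ with a posterior sample. The I-MMSE identity \cite{GSV} and convexity give
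\begin{align*}
I'(s)&=\frac{\theta^2N}2\E\int(1-\hat q^{\,p})-\frac n2\sum_xb_x^2\,\E(1-q_x)\\
&\le\frac{\theta^2N}2\int(1-\hat m^p)-\frac n2\sum_xb_x^2(1-m_x).
\end{align*}
The capacity of the Gaussian channel gives $I(0)\le\frac n2\sum_{x\in D}\log(1+b_x^2)$. Also $\log(1+b^2)-b^2(1-m)\le-2h(m)$. Thus $\E\log Z_D/N$ is at least (\ref{form}) evaluated at $m$, up to $o(1)$. A general profile is treated by truncating it below $1$ and averaging over boxes, using the concavity of $h$. This proves (b).

\emph{The metastable state.} Take the constant profile $q=q_\beta$. As in Lemma \ref{transfer}, $\E Y$ is at least the free energy of independent boxes, now with
\[
\xi(t)=\beta^2\big[(q^2+(1-q^2)t)^p-q^{2p}\big].
\]
Choose $t_*=q/(1+q)$ and write $y=q^2+(1-q^2)t$. Then
\[
\frac{\Psi(t)}{1-q^2}=\begin{cases}\beta^2py^{p-1}-(y-q^2)/(1-q)^2,&y\le q,\\-2V_\beta'(y),&y\ge q.\end{cases}
\]
The first expression is convex and vanishes at $y=q$ with slope $-2V_\beta''(q)<0$, so it is positive for $y<q$. The second is negative for $y>q$. Hence (\ref{CS}) applies.

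Adding $\frac12\log(1-q^2)-\beta^2(1-q^p)$ to (\ref{CS}) gives $-\beta^2/2-\Sigma$. Integration over the profiles within $R^{-C''}$ of $q_\beta$ loses only a factor $e^{o(N)}$. This proves (c).
\end{proof}

\section{Activated time scales}

I now reduce the theorem to two deterministic statements about the action, Propositions \ref{bottle} and \ref{cost}. They are proved in Section 4.

\subsection{The lifetime of a state}

The equations $V_K(q_K)=V_K'(q_K)=0$ give
\[
p=\sum_{k\ge2}q_K^k\Big/\sum_{k\ge2}\frac{q_K^k}k .
\]
The right side increases with $q_K$ and is about $3.28$ at $1/\sqrt2$. So $2q_K^2-1>0$ for $p\ge4$. Fix $a>0$ with $3a<2q_K^2-1$, and smooth functions
\[
1_{|q|\le a}\le\chi\le1_{|q|\le2a}\quad(\chi\text{ even}),\qquad 1_{q\le a}\le\tilde\chi\le1_{q\le2a}.
\]
On the torus define
\[
U[q]=\int\big[\chi(q)+\kappa\tilde\chi(q)\big],\qquad\A[q]=S_\beta[q]-\Sigma M^d .
\]
The first term of $U$ measures the melted volume. The second, with a small weight $\kappa\in(0,1)$, also detects domains where the sign of $\sigma$ is reversed.

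\begin{prop}\label{bottle}
Given $\varepsilon>0$, there are $\kappa,K,c>0$ such that, for $\beta$ close enough to $\beta_K$ and all $M\ge K\lambda$,
\begin{align*}
U[q]\le v_c&\ \Longrightarrow\ \A[q]\ge\min\Big(1,\;c\,\Sigma\int(q-q_\beta)^2\Big),\\
v_c-1\le U[q]\le v_c&\ \Longrightarrow\ \A[q]\ge(1-\varepsilon/3)\B .
\end{align*}
\end{prop}

For a reference configuration $\sigma$ and a small $\zeta_0>0$, define a region, its border and its core:
\[
\Reg(\sigma)=\{\eta:U\le v_c\},\qquad\partial\Reg(\sigma)=\{\eta:v_c-1\le U\le v_c\},
\]
\[
\Core(\sigma)=\Big\{\eta:\int(q-q_\beta)^2\le\zeta_0\Big\}.
\]
Call $(J,\sigma)$ good if $|J|\le R^C$ and
\begin{equation}\label{good}
\mu(\partial\Reg)\le e^{-(1-\varepsilon/2)\B N}\mu(\Core),\qquad\mu(\Reg\setminus\Core)\le e^{-cN}\mu(\Core).
\end{equation}
Since $M$ is bounded, Propositions \ref{statics}(a,c) and \ref{bottle} and Lemma \ref{transfer} show that $(J,\sigma)$ is good with probability tending to one.

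The relation $\eta\in\Core(\sigma)$ is symmetric, and $U<v_c-1$ on the core. Moreover, for small $\zeta_0$,
\begin{equation}\label{tri}
\eta\in\Core(\sigma)\ \Longrightarrow\ \Core(\eta)\subset\Reg(\sigma).
\end{equation}
Indeed, let $\eta'\in\Core(\eta)$. Outside a set of volume $C\zeta_0$, both $q_x(\sigma,\eta)$ and $q_x(\eta,\eta')$ are close to $q_\beta$. There the triangle inequality for angles bounds $q_x(\sigma,\eta')$ below by nearly $2q_\beta^2-1$, which exceeds $2a$.

Draw $\sigma$ from $\mu$, and then $\eta$ from $\mu_\sigma=\mu(\cdot\,|\,\Core(\sigma))$. I claim that the law of $\eta$ is within $o(1)$ of $\mu$ in total variation, on average over $J$. By (\ref{good}), the joint law is that close to the measure
\[
\frac{1_{\eta\in\Core(\sigma)}}{\mu(\Reg(\sigma))}\,\mu(d\sigma)\,\mu(d\eta).
\]
By (\ref{tri}), $\mu(\Reg(\sigma))\ge\mu(\Core(\eta))$ on its support. Its $\eta$-marginal is therefore at most $\mu$, and the claim follows.

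Put $f(\sigma)=\sigma/L^{d/2}$ and $f_s=e^{s\mathcal L}f$, so that $|f_s|\le1$ and $C(t)=\E\mu(|f_{t/2}|^2)$. For good $\sigma$, let $g(\eta)$ be a smooth function of $U$ that decreases from $1$ at $v_c-1$ to $0$ at $v_c$. Then $|\mathcal Lg|\le R^C1_{\partial\Reg(\sigma)}$. By reversibility and (\ref{good}), for $s\le e^{(1-\varepsilon)\B N}$,
\[
|\mu(gf_s)-\mu(gf)|\le s\,\mu(|\mathcal Lg|)=o(1)\,\mu(\Core(\sigma)).
\]
Since $1_{\Core}\le g\le1_{\Reg}$, this says that $\mu_\sigma(f_s)=\mu_\sigma(f)+o(1)$. Hence
\[
C(t)=\E\,\mu_\sigma(|f_{t/2}|^2)+o(1)\ge\E|\mu_\sigma(f_{t/2})|^2+o(1)=\E|\mu_\sigma(f)|^2+o(1).
\]

The last expectation is the mean overlap of two independent samples $\eta,\eta'$ from $\mu_\sigma$. With high probability both $\sigma$ and $\eta$ are good. In that case, using (\ref{tri}) in both directions,
\[
\mu\big(\Core(\sigma)\setminus\Core(\eta)\big)\le\mu\big(\Reg(\eta)\setminus\Core(\eta)\big)\le e^{-cN}\mu(\Reg(\sigma))\le2e^{-cN}\mu(\Core(\sigma)).
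\]
So $\eta'\in\Core(\eta)$ with high probability, and $\liminf C(t)\ge q_\beta-\sqrt{\zeta_0}$. Letting $\zeta_0\to0$ proves part (i).

\subsection{Growing a droplet}

Put
\[
\delta=\lambda^{-3/4},\qquad\theta=\beta-\delta .
\]
Let $A_j$ be the ball of radius $j\nu\lambda$ about the origin, for $0\le j\le j_*$. The last one, $A=A_{j_*}$, has radius $K_1\lambda$, and we take $K\ge3K_1$. Define the shells $\Gamma_j=A_j\setminus A_{j-1}$, with $\Gamma_0=\emptyset$, and the double shells $D_j=\Gamma_{j-1}\cup\Gamma_j$.

The parameters are chosen in this order: $K_1$ large, $\nu$ small, $\beta$ close to $\beta_K$, a tolerance $\zeta$ small, and finally $R\to\infty$.

\begin{prop}\label{cost}
For fixed $K_1$ and $\nu$, as $\beta\uparrow\beta_K$,
\[
\max_{j\le j_*}\Big\{\sum_{i=1}^j\big[s_\theta(D_i)-s_\theta(\Gamma_{i-1})\big]-s_\beta(A_j)\Big\}\le\B+o(\lambda^{d-1}).
\]
\end{prop}

Let $\mu_D(\cdot|\sigma)$ be the Gibbs measure conditioned to agree with $\sigma$ off $D$. A thin shell equilibrates quickly on the scale of $\B$, whatever its boundary condition.

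\begin{lem}\label{poinc}
For $\lambda$ large, with probability tending to one over $J$, every $j$, every boundary condition and every smooth $g$ satisfy
\[
\mathrm{Var}_{\mu_{D_j}}g\le\exp\big(C_{K_1}\sqrt\nu\,\lambda^{d-1}N\big)\,\mu_{D_j}(|\nabla g|^2).
\]
\end{lem}

\begin{proof}
Group the terms $J_x\cdot\Phi_x$ by unit cubes. The sum over one cube has variance at most $CN$. Its canonical metric is at most a constant times the Euclidean distance on $CN$ spins. By the Sudakov--Fernique and Borell inequalities, the event that its sup norm is at most $CN$ is overwhelming.

Cut $D=D_j$ into $O(\lambda)$ slabs of unit thickness, according to the first coordinate. Every hyperplane section of the $2$-neighbourhood of $D$ has area at most $C_{K_1}\sqrt\nu\lambda^{d-1}$. The cubes that interact with one slab, or across one cut, therefore contribute at most $\Lambda=C_{K_1}\sqrt\nu\lambda^{d-1}N$ to $|\beta H|$.

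Take $\sigma,\sigma'$ independent from $\mu_D$. Let $\eta^k$ agree with $\sigma'$ on the slabs up to $k$ and with $\sigma$ on the rest, and let $\bar\eta^k$ be the complementary hybrid. The pair $(\eta^k,\bar\eta^k)$ has density at most $e^{4\Lambda}$ with respect to $\mu_D\otimes\mu_D$. Also, $\eta^{k+1}$ is $\eta^k$ with one slab replaced by that of $\bar\eta^k$.

The conditional law of a slab has density between $e^{-2\Lambda}$ and $e^{2\Lambda}$ with respect to the uniform law. The Poincar\'e constant of the uniform law on the product of spheres is bounded. Hence
\[
\E\big(g(\eta^{k+1})-g(\eta^k)\big)^2\le Ce^{10\Lambda}\mu_D(|\nabla g|^2).
\]
Sum over $k$, using the Cauchy--Schwarz inequality.
\end{proof}

\emph{The path.} Given $J$ and $\sigma^0$, set
\[
J'=J-\delta\Phi(\sigma^0),\qquad H'=J'\cdot\Phi .
\]
Obtain $\sigma^j$ from $\sigma^{j-1}$ by resampling $D_j$ with weight $e^{\theta H'}$. Thus $\sigma^j=\sigma^0$ off $A_j$. This path is only a device for estimating the Dirichlet form of the true dynamics.

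If $(J,\sigma^0)$ has law $\PP_\beta$, then $(J',\sigma^0)$ has law $\PP_\theta$, and so does every $(J',\sigma^j)$. Let $Z'$ denote the partition functions of Section 2.3 built from $\theta H'$, and $Z$ those built from $\beta H$. The following events are then overwhelming, for all $j$:
\begin{gather}
\log\frac{Z'_{D_j}(\sigma^{j-1})}{Z'_{\Gamma_{j-1}}(\sigma^{j-1})}\ge N\big[F_\theta(D_j)-F_\theta(\Gamma_{j-1})-2\zeta\big],\label{g1}\\
|H'(\sigma^j)-H'(\sigma^0)|\le N\zeta,\qquad\log Z_{A_j}(\sigma^0)\le N[F_\beta(A_j)+\zeta].\label{g2}
\end{gather}
The bounds on partition functions are Proposition \ref{statics}(b). The energy bound holds because the terms of $H'(\sigma^j)$ near $A$ add up to a Gaussian variable with variance $O(N)$, whose mean does not depend on $j$.

One more event is needed. Redefine $f$ as the vector $(\sigma_x\otimes\sigma_x)_{x\in A}$, normalized to unit length, so that $f(\sigma)\cdot f(\eta)$ is the average of $q_x^2$ over $A$. Put $\alpha=\varepsilon^2$ and
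\[
\mathcal T=\Big\{\sigma:\ \mu_A\big(f(\sigma)\cdot f(\eta)\ge\alpha^2/2\,\big|\,\sigma\big)\le e^{-N(2\B+\lambda^{d-1})}\Big\}.
\]
By (\ref{Vlow}), a profile with mean square at least $\alpha^2/2$ on $A$ has action at least $c\alpha^2K_1^d\lambda^{d-1}$. The profile that vanishes on $A$ shows that $s_\beta(A)\le CK_1^{d-1}\lambda^{d-1}$. So for large $K_1$, Proposition \ref{statics}(a,b) makes $\sigma^0\in\mathcal T$ overwhelming.

Let $\mathcal G$ be the intersection of all these events. It is local, so by Lemma \ref{transfer} its probability tends to one in equilibrium. From here on $J$ is fixed and $\sigma^0$ has law $\mu$.

\emph{The density of the path.} Let $\pi_j$ be the density of $\sigma^j$ on $A_j$, given $\sigma^0$, on the event that (\ref{g1}) holds at the steps up to $j$. I claim that
\begin{equation}\label{dens}
\pi_j(\eta)\le\exp\Big(\theta[H'(\eta)-H'(\sigma^0)]-N\sum_{i\le j}\big[F_\theta(D_i)-F_\theta(\Gamma_{i-1})-2\zeta\big]\Big).
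\end{equation}
This follows by induction. To obtain $\pi_j(\eta)$, integrate $\pi_{j-1}(\sigma)$ over the old spins in $\Gamma_{j-1}$, and multiply by the resampling density $e^{\theta H'(\eta)}/\int e^{\theta H'}d\sigma_{D_j}$. By the bound for $j-1$, the new factor is
\[
\int e^{\theta H'}d\sigma_{\Gamma_{j-1}}\Big/\int e^{\theta H'}d\sigma_{D_j}.
\]
This is the reciprocal of the ratio in (\ref{g1}), which proves (\ref{dens}).

Let $A_j^+$ be the $2$-neighbourhood of $A_j$. If $\eta=\sigma^0$ off $A_j$, then, since $p$ is even,
\[
H(\eta)-H(\sigma^0)=H'(\eta)-H'(\sigma^0)-\delta N\!\int(1-\hat q^{\,p})\ge H'(\eta)-H'(\sigma^0)-\delta N|A_j^+|.
\]
Combine this with (\ref{g2}) and (\ref{dens}). On $\mathcal G$, the law of $\sigma^j$ given $\sigma^0$ is at most $e^{N\Delta_j}\mu_{A_j}(\cdot|\sigma^0)$, where
\[
\Delta_j=F_\beta(A_j)-\sum_{i\le j}\big[F_\theta(D_i)-F_\theta(\Gamma_{i-1})\big]+\beta\delta|A_j^+|+O(\zeta).
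\]
The volume terms linear in $\delta$ cancel, because
\[
-\frac{\beta^2}2+\frac{\theta^2}2+\beta\delta=\frac{\delta^2}2 .
\]
What remains is the expression in Proposition \ref{cost}, plus
\[
\tfrac12\delta^2|A_j|+\beta\delta|A_j^+\setminus A_j|+O(\zeta)=O(\lambda^{d-3/2})+O(\zeta).
\]
So we may take $\Delta_j\le\Delta_*:=(1+\varepsilon/4)\B$. Averaging over $\sigma^0$ shows that on $\mathcal G$ the law of each $\sigma^j$ is at most $e^{N\Delta_*}\mu$.

\emph{Loss of memory.} Let $f_t=e^{t\mathcal L}f$. Then $|f_t|\le1$ and, by the spectral theorem, $\mu(|\nabla f_t|^2)\le1/t$. Choose $\nu$ so that the constant in Lemma \ref{poinc} is at most $e^{\varepsilon\B N/4}$.

The configurations $\sigma^{j-1}$ and $\sigma^j$ agree off $D_j$, so the function $\mu_{D_j}(f_t|\cdot)$ takes the same value at both. Comparing each of them with this value gives
\[
\E\big[|f_t(\sigma^j)-f_t(\sigma^{j-1})|;\mathcal G\big]\le2\Big(\frac{e^{N\Delta_*}e^{\varepsilon\B N/4}}t\Big)^{1/2}.
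\]
This tends to zero for $t\ge e^{(1+\varepsilon)\B N}$. Since $j_*$ does not depend on $R$, translation invariance yields
\begin{equation}\label{end}
\E\,q_x(\sigma(0),\sigma(t))^2=\E\,f(\sigma^0)\cdot f_t(\sigma^0)=\E\big[f(\sigma^0)\cdot f_t(\sigma^{j_*});\mathcal G\big]+o(1).
\end{equation}

Fix the spins off $A$ and a vector $v$ with $|v|\le1$. Let
\[
\mathcal T_v=\{\sigma\in\mathcal T:f(\sigma)\cdot v\ge\alpha\}.
\]
Two independent samples $\sigma,\eta$ from $\mu_A$ conditioned on $\mathcal T_v$ have $\E f(\sigma)\cdot f(\eta)\ge\alpha^2$. Hence $f(\sigma)\cdot f(\eta)\ge\alpha^2/2$ with probability at least $\alpha^2/2$. By the definition of $\mathcal T$, the same probability is at most $e^{-N(2\B+\lambda^{d-1})}/\mu_A(\mathcal T_v)$. Therefore
\[
\mu_A(\mathcal T_v)\le2\alpha^{-2}e^{-N(2\B+\lambda^{d-1})}.
\]
On $\mathcal G$, the law of $(\sigma^0,\sigma^{j_*})$ is at most $e^{N\Delta_*}$ times a law in which the two are independent samples from $\mu_A$, given their common exterior. Take $v=f_t(\sigma^{j_*})$. Since $\Delta_*<2\B$, the probability that $\mathcal G$ occurs and $f(\sigma^0)\cdot v\ge\alpha$ tends to zero. So (\ref{end}) is at most $\alpha+o(1)$, which proves part (ii).

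\section{The evaluation of the barrier}

For $\beta$ near $\beta_K$ put
\[
W(q)=V_\beta(|q|)-\Sigma+\Sigma\chi(q),\qquad\En[q]=\int\Big[W(q)+\frac{\beta^2}2k_q\Big],\qquad u=\int\chi(q).
\]
Then $W\ge0$, and $W(q)\ge c(q-q_\beta)^2$ for $q\ge a$. On the torus, $\A=\En-\Sigma u$.

I will also use the pointwise inequality
\begin{equation}\label{sub}
k_{q\vee q_\beta}+k_{q\wedge q_\beta}\le k_q .
\end{equation}
To see it, note that $\psi*(q\vee q_\beta)$ and $\psi*(q\wedge q_\beta)$ have the same sum as $\psi*q$ and $q_\beta$, and are further apart. Convexity of the $p$-th power then gives (\ref{sub}).

\subsection{Two isoperimetric inequalities}

The first inequality is crude, but it covers profiles of either sign. Let
\[
\Theta(s,s')=W(s)+W(s')+\frac{\beta^2}2\Big[s^p+s'^p-2\Big(\frac{s+s'}2\Big)^p\Big].
\]
By Jensen's inequality, $\psi*W(q)+\frac{\beta^2}2k_q$ at $x$ is at least half the mean of $\Theta(q(y),q(y'))$, with $y,y'$ drawn independently from $\psi(x-\cdot)$. At $\beta_K$, the function $\Theta$ vanishes only for $s=s'\in\{0,\pm q_K\}$. So $\Theta\ge c$ for $s\le2a\le s'$, uniformly near $\beta_K$. With $\Omega=\{q\le2a\}$ this gives
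\[
\En[q]\ge c\int(\psi*1_\Omega)(1-\psi*1_\Omega).
\]
In one dimension and at $\beta_K$, the same bound shows that $\Upsilon>0$.

On the torus, use a grid of cubes so small that $\psi\ge c$ between points of equal or adjacent cubes. Call a cube full if $\Omega$ covers more than half of it. A cube that is not full contributes at least $c$ times its volume in $\Omega$. Each adjacent pair with exactly one full cube contributes at least $c$. The edge-isoperimetric inequality on the discrete torus then gives
\begin{equation}\label{crude}
\En[q]\ge c\min\big(|\Omega|,|\Omega|^{(d-1)/d}\big)\qquad\text{if }|\Omega|\le M^d/4 .
\end{equation}

The second inequality is sharp. It rests on a comparison of spherical and planar walls. Let $q(x)=\varphi(|x|-r)$ with $\varphi$ bounded and monotone. For $|y|\le1$ and $|x|=r+O(1)$,
\[
|x+y|=|x|+y\cdot\frac x{|x|}+O(1/r).
\]
Since $\varphi$ is monotone and $\psi$ is bounded, it follows that
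\begin{equation}\label{curv}
k_q(x)=k_\varphi(|x|-r)+O(1/r).
\end{equation}

\begin{lem}\label{iso}
For every $\varepsilon'>0$ there is $C$ such that the following holds for $\beta$ close enough to $\beta_K$. If $q:\mathbb R^d\to[0,q_\beta]$ equals $q_\beta$ off a bounded set, then
\[
\En[q]\ge(1-\varepsilon')\Upsilon P(u)-C .
\]
\end{lem}

\begin{proof}
As $\beta\uparrow\beta_K$, we have $W(q_\beta s/q_K)\ge(1-o(1))V_K(s)$ uniformly on $[0,q_K]$. Near the two endpoints this follows from the non-degeneracy of the minima, and elsewhere from uniform convergence. After rescaling $q$ by $q_K/q_\beta$, it thus suffices to bound
\[
\En_K[q]=\int\Big[V_K(q)+\frac{\beta_K^2}2k_q\Big]
\]
from below in terms of $v=|\{q\le3a\}|\ge u$, for large $v$.

Put $g=q_K-q$ and $\Xi(s)=(q_K-s)^p-q_K^p+pq_K^{p-1}s$. Then
\[
\int k_q=\int\big[\Xi(g)-\Xi(\psi*g)\big].
\]
The function $\Xi$ is a positive mixture of the functions $(s-t)_+$, and
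\[
\int(\psi*g-t)_+=\sup_E\int_E(\psi*g-t).
\]
By Riesz's inequality \cite{LL}, symmetric decreasing rearrangement of $g$ does not decrease this supremum. It therefore does not increase $\En_K$. So we may assume that $q(x)=\varphi(|x|-r)$, with $\varphi$ non-decreasing and $\omega_dr^d=v$. We may also assume that $\En_K\le\Upsilon P(v)$.

Fix a small $\iota>0$. The set $\{\iota\le q\le q_K-\iota\}$ has volume at most $C_\iota r^{d-1}$, and $\varphi$ crosses the level $3a$ at $0$. Hence there is $z_0$, depending only on $\iota$, such that $\varphi<\iota$ for $z<-z_0+2$ and $\varphi>q_K-\iota$ for $z>z_0-2$.

Replace $\varphi$ by $0$ to the left of $-z_0$ and by $q_K$ to the right of $z_0$. The result is admissible in (\ref{ups}). Its action exceeds that of $\varphi$ on $[-z_0,z_0]$ by at most $C\iota$. By (\ref{curv}),
\[
\En_K[q]\ge d\omega_d(r-z_0)^{d-1}\big(\Upsilon-C\iota-O(1/r)\big),
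\]
which proves the lemma.
\end{proof}

\subsection{The bottleneck}

I now prove Proposition \ref{bottle}. We may assume that $U\le v_c$ and $\A\le\B$, so that $\En\le C\lambda^{d-1}$. Since $W\ge c$ on $[a,2a]$,
\[
|\Omega|\le v_c/\kappa+C\En\le M^d/4,
\]
provided $K$ is large in terms of $\kappa$. Then (\ref{crude}) improves this to $|\Omega|\le C\lambda^d$, with $C$ independent of $\kappa$. Consequently
\begin{equation}\label{L2}
\int(q-q_\beta)^2\le C(\En+|\Omega|)\le C\lambda^d .
\end{equation}

Replace $q$ by $|q|\wedge q_\beta$. This keeps $u$ and, by (\ref{sub}), does not increase $\En$. In each coordinate direction choose a slab of thickness $10$ that carries at most a fraction $C/M$ of the integral (\ref{L2}). Set the profile equal to $q_\beta$ on the middle part of each slab, of thickness $4$, and unfold the torus into $\mathbb R^d$.

We have $k_q\le C\psi*(q-q_\beta)^2$ and $\chi(q)\le C(q-q_\beta)^2$. So this operation raises $\En$, and lowers $u$, by at most $C\lambda^d/M\le C\lambda^{d-1}/K$. Lemma \ref{iso} now shows that for any $\varepsilon'>0$, if $K$ and $\lambda$ are large, the original profile satisfies
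\begin{equation}\label{sharp}
\En\ge\Upsilon P(u)-\varepsilon'\lambda^{d-1}.
\end{equation}

Suppose that $U\ge v_c-1$. Then $v_c-1-C\kappa\lambda^d\le u\le v_c$, and
\[
\A\ge\Upsilon P(u)-\Sigma u-\varepsilon'\lambda^{d-1}\ge(1-\varepsilon/3)\B
\]
for small $\kappa$ and $\varepsilon'$. This is the second assertion.

For the first assertion, suppose that $\A\le1$. For $u\le v_c$ we have $\Sigma u\le(1-1/d)\Upsilon P(u)$. Together with (\ref{sharp}) this gives $\En\le d(1+\varepsilon'\lambda^{d-1})$. By (\ref{crude}), $|\Omega|^{1/d}$ is then a small multiple of $\lambda$. Using (\ref{crude}) again,
\[
\En\ge2\Sigma|\Omega|\ge2\Sigma u .
\]
So $\A\ge\En/2\ge c\,\Sigma(\En+|\Omega|)$, and (\ref{L2}) completes the proof.

\subsection{The cost of the droplet}

I finally prove Proposition \ref{cost}. Constants may now depend on $K_1$ and $\nu$. For each region $D$ involved, the profile that vanishes on $D$ has action at most $C\lambda^{d-1}$. Below, a minimizer means a non-negative profile whose action is within $1$ of the infimum.

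\emph{The shells add up.} I first show that
\begin{equation}\label{swap}
s_\theta(D_i)+s_\theta(A_{i-1})\le s_\theta(A_i)+s_\theta(\Gamma_{i-1})+o(\lambda^{d-1}).
\end{equation}
For $i\le2$ the two sides contain the same regions. For $i>2$, take minimizers $q$ for $A_i$ and $q'$ for $\Gamma_{i-1}$. By (\ref{Vlow}) at inverse temperature $\theta$, and the Cauchy--Schwarz inequality,
\[
\int_{\Gamma_{i-1}}(q+q')\le C\big(\lambda^d\cdot\lambda^{d-1}/\delta\big)^{1/2}=C\lambda^{d-1/8}.
\]
The shell has thickness $\nu\lambda$. It therefore contains a sphere whose $2$-neighbourhood lies in the shell and carries at most $C\lambda^{d-9/8}$ of this integral.

Exchange $q$ and $q'$ inside this sphere. One of the resulting profiles is admissible for $D_i$ and the other for $A_{i-1}$. The sum of the potential terms is unchanged, and the sum of the $k$ terms changes by at most $C\lambda^{d-9/8}$. This proves (\ref{swap}). Summing it over $i$,
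\begin{equation}\label{tele}
\sum_{i\le j}\big[s_\theta(D_i)-s_\theta(\Gamma_{i-1})\big]\le s_\theta(A_j)+o(\lambda^{d-1}).
\end{equation}

\emph{The frozen wall cancels.} Let $D=A_j$ have radius $r$ and volume $v$, and let $q$ be a minimizer of $S_{\beta,D}$. Put $q^+=q\vee q_\beta$ and $q^-=q\wedge q_\beta$. The action due to the frozen boundary is
\[
S_{\rm w}=\int_D\big[V_\beta(q^+)-\Sigma\big]+\frac{\beta^2}2\int k_{q^+},
\]
in which both integrands are non-negative. By (\ref{sub}), with $u=\int\chi(q^-)\le v$,
\[
S_{\beta,D}[q]\ge S_{\rm w}+\Sigma v+\En[q^-]-\Sigma u .
\]
In particular $S_{\rm w}\le C\lambda^{d-1}$. Apply Lemma \ref{iso} to $q^-$. The function $\Upsilon P(u)-\Sigma u$ is concave, so its minimum on $[0,v]$ is at an endpoint. We obtain
\begin{equation}\label{cold}
s_\beta(D)\ge S_{\rm w}+\min\big(\Sigma v,\Upsilon P(v)\big)-o(\lambda^{d-1}).
\end{equation}

The bound on $S_{\rm w}$ gives $\int_D(q^+-q_\beta)^2\le C\lambda^{d-1}$. By Cauchy--Schwarz, the integral of $q^+-q_\beta$ over the outer layer of $D$ of depth $\sqrt\lambda$ is at most $C\lambda^{d-3/4}$. Hence there is a radius $r'\in[r-\sqrt\lambda,\,r-\sqrt\lambda/2]$ with
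\[
\int_{||x|-r'|\le2}(q^+-q_\beta)\le C\lambda^{d-5/4}.
\]
Take $\varphi$ with action at most $\Upsilon+\varepsilon'$ in (\ref{ups}), translated so that $\varphi=q_K$ on $[-2,\infty)$. Define
\[
\tilde q(x)=\begin{cases}q^+(x),&|x|>r',\\ (q_\beta/q_K)\,\varphi(|x|-r'),&|x|\le r'.\end{cases}
\]
Inside $D$ this profile vanishes except on a volume $O(\lambda^{d-1/2})$. Replacing $\beta$ by $\theta$ raises its potential by at most $\beta\delta$ per unit of that volume, and lowers its $k$ term. By (\ref{curv}),
\[
s_\theta(D)\le S_{\theta,D}[\tilde q]\le S_{\rm w}+(\Upsilon+\varepsilon'+o(1))P(v)+C(\Sigma+\delta)\lambda^{d-1/2}+C\lambda^{d-5/4}.
\]
The last two terms are $o(\lambda^{d-1})$, and $\varepsilon'$ is arbitrary. Subtracting (\ref{cold}) gives
\[
s_\theta(D)-s_\beta(D)\le\big(\Upsilon P(v)-\Sigma v\big)_++o(\lambda^{d-1})\le\B+o(\lambda^{d-1}).
\]
With (\ref{tele}), this proves Proposition \ref{cost} and completes the proof of the theorem.

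\section{Conclusions}

Near $T_K$, the equilibrium correlation of the spherical Kac model stays at or above $q_\beta$ up to times $\exp((1-o(1))\B R^d)$. It is small from times $\exp((1+o(1))\B R^d)$ onwards. This proves the modified Adam--Gibbs relation proposed in \cite{F06} for the dynamics itself, and identifies its constant.

Since the proof assumes no ansatz, replica symmetry breaking in the instanton changes neither the exponent nor the leading constant in this regime. The static barrier is also the dynamical one, because a slightly heated droplet can be grown through local moves at a negligible extra cost.

The theorem has limits. It is proved for even $p$ and radial non-increasing kernels, and it gives only the leading term as $T\downarrow T_K$. The upper bound holds for all large volumes. The lower bound requires $L/R$ to be fixed, though arbitrarily large, or, by a diagonal argument, to diverge sufficiently slowly. It therefore covers only part of the regime $L\gg R\gg\ell\gg\log L$ of \cite{F06}. I do not claim it when $L\to\infty$ is taken first. Droplets born far away or at exceptional sites could then speed up the relaxation, as distant droplets do in the Ising model \cite{SS}.

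\end{document}
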